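# The index of a klt threefold singularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Shokurov's index conjecture for klt threefolds: the index at a closed point is bounded in terms of the minimal log discrepancy at that point. When the minimal log discrepancy is 1, the possible indices are exactly 1, 2, 3, 4, 5, 6, 8 and 9.

## 1. Introduction

We work over $\mathbb C$. Let $P$ be a closed point of a normal $\mathbb Q$-Gorenstein variety $X$. The *index* at $P$ is the least $r>0$ such that $rK_X$ is Cartier at $P$. We write $\operatorname{mld}_PX$ for the infimum of the log discrepancies of the divisors with centre $P$. Shokurov conjectured that the index is bounded in terms of $\dim X$ and $\operatorname{mld}_PX$.

**Previous results.**

- Kawakita [Ka] proved that a *canonical* threefold has index at most 6 at a point that is a crepant centre, that is, where $\operatorname{mld}_PX=1$. He deduced the conjecture for canonical threefolds.
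- The constant 6 cannot be lowered. Indices 1 to 4 occur in [Ka, Example 4.3], and Prokhorov [P1] constructed examples of index 5 and 6.
- The conjecture holds for threefolds with $\operatorname{mld}_PX=0$ [I, F] and for terminal threefold pairs [HLL]. It also holds for surfaces [CH], toric singularities [A] and quotient singularities [NS1].
- Nakamura and Shibata [NS2] recently found log canonical threefolds with $\operatorname{mld}_PX=1$ and arbitrary index. They proposed restricting the conjecture to klt singularities.

We prove the klt conjecture in dimension three. We also find the optimal form of Kawakita's theorem when "canonical" is weakened to "klt".

**Theorem A.** *For every $a>0$ there is a number $R(a)$ such that every klt threefold singularity $P\in X$ with $\operatorname{mld}_PX=a$ has index at most $R(a)$.*

**Theorem B.** *The set of indices of klt threefold singularities $P\in X$ with $\operatorname{mld}_PX=1$ is exactly*
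$$\{1,2,3,4,5,6,8,9\}.$$

We do not assume that $X$ is $\mathbb Q$-factorial or has an isolated singularity. Divisors over curves through $P$ may have arbitrarily small log discrepancy. By [NS2], neither theorem holds with "log canonical" in place of "klt". We do not compute $R(a)$ for $a\ne1$.

**Method.** For Theorem B we use an equivariant version of Kawakita's divisor $F$ and replace Riemann–Roch by a Lefschetz formula. Its local terms turn out to be totally positive algebraic numbers. The Bernoulli function enters as in the terminal lemma [R].

For Theorem A we perturb a valuation computing the minimal log discrepancy by a group element close to the identity. This is inspired by Ambro's geometry of numbers [A] and by the Hensel lifting of arcs familiar from motivic integration. Proposition 5.3 is an equivariant relative of the gonality bounds of Birkar and Loginov [BL].

## 2. Setting

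### Standard tools

We freely use the equivariant minimal model program (MMP) in dimension at most three [P2]. We also use Kawamata–Viehweg vanishing, inversion of adjunction and the behaviour of discrepancies under finite maps [KM]. Smooth points count as compound Du Val (cDV) points.

**(T1)** A Gorenstein canonical threefold point is cDV if and only if it is not the centre of a crepant divisor [KM, §5.3]. A Gorenstein terminal threefold has isolated cDV singularities, and its $\mathbb Q$-Cartier Weil divisors are Cartier [Kw, §5].

**(T2)** Let $(Y,S+\sum d_iD_i)$ be plt. A prime divisor $\Gamma\subset S$ has coefficient $1-(1-\sum k_id_i)/m<1$ in the different. Here $m\ge1$ and $k_i\ge0$ are integers, and $k_i\geq1$ if $\Gamma\subset D_i$. If $m=1$, then $Y$ is smooth at the generic point of $\Gamma$ [K+, Chapter 16].

**(T3)** Let a finite group act on a klt pair $(Y,\Delta)$ and fix a closed point $Q$. Then there is an equivariant *plt blow-up* $Y'\to Y$. This means that the fibre over $Q$ is a $\mathbb Q$-Cartier prime divisor $S$, the pair $(Y',S+\Delta')$ is plt, and $-(K_S+\operatorname{Diff}\Delta')$ is ample. It is obtained by pulling back a plt blow-up of the quotient pair [X, Lemma 1], [LX, Lemma 2.13].

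### The index-one cover

Put $\mathbf e(t)=\exp(2\pi it)$. Let $P\in X$ be a klt threefold germ of index $r$, and let $a=\operatorname{mld}_PX$. Write $X=V/G$, where $o\in V$ is the index-one cover. Then $V$ is Gorenstein canonical, and $G$ is cyclic of order $r$ and acts freely in codimension one. There is a generator $\omega$ of $\omega_V$ on which $G$ acts by a **faithful** character $\kappa$. We write $\chi_\varphi$ for the character of a semi-invariant $\varphi$.

A *valuation* means $v=c\operatorname{ord}_E$, where $E$ is a prime divisor on a birational model and $c\in\mathbb Q_{>0}$. For a rational top form $\lambda$ put $A_\lambda(v)=c(1+\operatorname{ord}_E\lambda)$. This number is unchanged under finite field extensions, and $A_{\varphi\lambda}(v)=A_\lambda(v)+v(\varphi)$. Put $A=A_\omega$.

Call a valuation of $\mathbb C(V)$ *admissible* if it is centred at $o$ and takes integer values on $\mathbb C(X)^*$. Then
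$$a=\min\{A(v): v\text{ admissible}\}.$$

Fix an admissible $v$ with $A(v)=a$. Then $v=\frac1q\operatorname{ord}_E$, where $q$ is the order of the inertia group of $E$. This group has a generator $g_0$ with
$$g_0^*\varphi/\varphi\equiv\mathbf e(v(\varphi))\pmod{\mathfrak m_v}\quad(\varphi\in\mathbb C(V)^*),\qquad \kappa(g_0)=\mathbf e(a).\tag{2.1}$$
Since $\kappa$ is faithful, $q$ is the denominator of $a$.

If a subgroup $H\subset G$ contains $g_0$, then $V/H$ is klt, has index $|H|$, and has the same minimal log discrepancy $a$. We may therefore pass to such subgroups.

### Models and charts

A *model* is a $G$-equivariant projective crepant birational morphism $\pi\colon W\to V$ with $W$ normal. Put $W_o=\pi^{-1}(o)$. A *terminal model* is a model that is terminal and $G\mathbb Q$-factorial. Terminal models exist by the MMP.

Let $Q\in W_o$ be a cDV point with stabiliser $G_Q$. A *chart* at $Q$ consists of $G_Q$-semi-invariant generators $x_1,\dots,x_4$ of the maximal ideal. They identify the analytic germ with a hypersurface $(f=0)\subset\mathbb C^4$, where $f$ is semi-invariant. At a smooth point we take $f$ to be an extra coordinate, with any character. With $\chi_i=\chi_{x_i}$, the residue formula gives
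$$\kappa=\chi_1\chi_2\chi_3\chi_4\chi_f^{-1}\quad\text{on }G_Q.\tag{2.2}$$

A *weight for* $h\in G_Q$ is a vector $w\in\mathbb Q_{\geq 0}^4$ with $\mathbf e(w_i)=\chi_i(h)$. We require all $w_i>0$, except that $w_1=0$ is allowed when the $x_1$-axis lies in $W_o$. Put
$$b(w)=\sum w_i-w(f).$$
By (2.2), $\mathbf e(b(w))=\kappa(h)$.

**Lemma 2.1.** *We have $a\le b(w)$ in each of the following cases.*

1. *$b(w)<1$.*
2. *All $w_i>0$, and the $w$-initial form of $f$ has a simple irreducible factor other than a coordinate.*

*Proof.* Let $U=\mathbb C^4/\langle h\rangle$. Let $S\subset U$ be the image of $(f=0)$, and let $\Delta$ be the branch divisor with its standard coefficients. Then $K_U+S+\Delta$ pulls back to $K_{\mathbb C^4}+(f=0)$. So $(U,S+\Delta)$ is plt, and $K_S+\operatorname{Diff}\Delta$ pulls back to $K_W$. Every divisor over $(S,\operatorname{Diff}\Delta)$ centred in the image of $W_o$ therefore has log discrepancy at least $a$. Working analytically makes no difference, since this is read off from a log resolution.

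The vector $w$ lies in the lattice of the toric variety $U$. Let $U'\to U$ be the toric blow-up along its ray. The exceptional divisor $D$ has log discrepancy $b'$ for $(U,S+\Delta)$, where $0<b'\le b(w)$. The crepant pull-back is $K_{U'}+S'+\Delta'+(1-b')D$. Since $D$ is $\mathbb Q$-Cartier, it meets $S'$ in a divisor.

In case 1, by (T2), each component of $D\cap S'$ has coefficient at least $1-b'$ in the different. Hence $a\le b'$.

In case 2, the open orbit of $D$ is a quotient of $(\mathbb C^*)^4$, and $S'|_D$ pulls back to the divisor of the initial form. So $S'$ and $D$ are generically transversal along some component that meets the open orbit. There $U'$ is smooth and $\Delta'$ is absent. This component has coefficient $1-b'$, and again $a\le b'$. ∎

At a smooth point we also use monomial valuations in three semi-invariant coordinates. Suppose the weights $w_i\geq0$ satisfy $\mathbf e(w_i)=\chi_i(h)$ and the centre lies in $W_o$. Then the monomial valuation is admissible and has $A=\sum w_i$.

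## 3. Proof of Theorem B

In §§3.1–3.2 we assume $a=1$. Then $g_0=1$, so we may pass to any subgroup of $G$. We write $\mu_n$ for the subgroup of order $n$.

### 3.1. A positive fixed point formula

**Lemma 3.1.** *There are a terminal model $W$ and an effective invariant Cartier divisor $F$ supported in $W_o$ such that $-F$ is $\pi$-nef, $H^0(\mathcal O_F)=\mathbb C$, and $H^i(\mathcal O_F)=0$ for $i>0$.*

*Proof.* On a terminal model put $F=\sum_{D\subset W_o}\operatorname{ord}_D(\mathfrak m_o)D$. It is nonzero because $E$ is crepant. The sections of $\mathcal O_W(-F)$ given by $\mathfrak m_o$ have no common divisorial zero. So the equivariant $(-F)$-MMP over $V$ consists of flops, and after running it $-F$ is nef.

By (T1), $F$ is Cartier. We have $\pi_*\mathcal O_W(-F)=\mathfrak m_o$, and the higher direct images of $\mathcal O_W$ and $\mathcal O_W(-F)$ vanish. The lemma follows. ∎

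Fix such $W$ and $F$.

**Lemma 3.2.** *Let $g\ne1$. No positive-dimensional irreducible component of the fixed locus $W^g$ lies in $W_o$. Moreover, $F\cdot\Gamma=0$ for every curve $\Gamma\subset W^g\cap W_o$.*

*Proof.* At a general point of such a component, $W$ is smooth and $g$ has one or two normal weights in $(0,1)$. Their sum is not an integer, because $\kappa(g)\neq1$. For $g$ or for $g^{-1}$ the sum is therefore less than 1. The corresponding monomial valuation contradicts $a=1$.

It follows that $\Gamma$ lies in a fixed surface $D\not\subset W_o$. Since $G$ acts freely in codimension one on $V$, the image $\pi(D)$ is a curve. The nef divisor $-F$ has degree zero on the general fibre of $D\to\pi(D)$. It thus has degree zero on every component of every fibre. ∎

Define $B(\mathbf e(t))=t-\frac12$ for $0<t<1$, and $B(1)=0$. In a chart at $Q\in F$ put
$$\Phi(h)=\sum_{i=1}^4B(\chi_i(h))-B(\chi_f(h))-B(\kappa(h))\qquad(h\in G_Q).$$
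Then $\Phi(h^{-1})=-\Phi(h)$. Let $d(h)$ be the number of $i$ with $\chi_i(h)=1$, minus 1 if $\chi_f(h)=1$.

**Lemma 3.3.** *We always have $|\Phi(h)|\le\frac12$. If $Q$ is isolated in $W^h$, then $\Phi(h)=0$ and $d(h)=0$.*

*Proof.* Suppose $Q$ is not isolated in $W^h$. Looking at a nearby smooth fixed point, we see that $\chi_f(h)$ is one of the $\chi_i(h)$ and that one of the other three equals 1. So $\Phi(h)$ has the form $B(s)+B(s')-B(ss')$, which lies in $\{0,\pm\frac12\}$.

Suppose $Q$ is isolated. The fixed subspace of $h$ in $\mathbb C^4$ is then zero, or a line on which $f$ does not vanish identically. So $d(h)\le0$. Represent $\chi_i(h)$, $\chi_f(h)$, $\kappa(h)$ by $w_i,e,\theta\in(0,1]$. Lemma 2.1 gives $\sum w_i-e\ge b(w)\ge1$. The left side is congruent to $\theta\in(0,1)$ modulo $\mathbb Z$. Hence
$$1\le\sum w_i-e-\theta=1+\Phi(h)+\tfrac12d(h).$$
The same inequality holds for $h^{-1}$, and the two together give the claim. ∎

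Let $Q$ be an isolated fixed point of $g$, and let $k_Q(g)$ be the length of the fixed scheme at $Q$. After reordering the coordinates, there are two cases. All characters below are evaluated at $g$.

- **Type I.** No $\chi_i$ equals 1. Then $\chi_f\ne1$ and $k_Q(g)=1$. Put $\tau_Q=(1-\chi_f)/\prod_{i=1}^4(1-\chi_i)$.
- **Type II.** Only $\chi_4$ equals 1. Then $\chi_f=1$ and $k_Q(g)=\operatorname{ord}f(0,0,0,x_4)$. Put $\tau_Q=k_Q(g)/\prod_{i=1}^3(1-\chi_i)$.

Let $\phi_Q$ be the character of a semi-invariant local equation of $F$ at $Q$. Put
$$\Sigma(g)=\{Q\in F^g:\phi_Q(g)\ne1\}.$$
Near a point $Q\in\Sigma(g)$ the equation of $F$ vanishes on $W^g$. So $Q$ is isolated in $W^g$ by Lemma 3.2. Define
$$u_Q(g)=\frac{|1-\phi_Q(g)|^2}{1-\kappa(g)^{-1}}\,\tau_Q .$$

**Proposition 3.4.** *For $g\ne1$, each $u_Q(g)$ is a totally positive algebraic number, and*
$$\sum_{Q\in\Sigma(g)}u_Q(g)=1.$$

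*Proof.* For a root of unity $s\neq1$ we have $1-s=|1-s|\exp(\pi iB(s))$. So the argument of $u_Q(g)$ is $-\pi\Phi(g)=0$. The conjugates of $u_Q(g)$ are the numbers $u_Q(g')$ for the generators $g'$ of $\langle g\rangle$, so they are positive too.

We apply the Lefschetz–Riemann–Roch theorem [BFQ] to the projective scheme $F$. It attaches a class $\xi_C\in K_0(\operatorname{Coh}C)\otimes\mathbb C$ to each connected component $C$ of $F^g$, so that for every equivariant line bundle $\mathcal L$,
$$\sum_i(-1)^i\operatorname{tr}\bigl(g\mid H^i(F,\mathcal L)\bigr)=\sum_C\lambda_C\,\chi(C,\mathcal L\otimes\xi_C).$$
Here $\lambda_C$ is the eigenvalue of $g$ on $\mathcal L|_C$. At an isolated point, with $F$ embedded equivariantly in a smooth germ $U$, the term for $\mathcal O_F$ is
$$\frac{\sum_i(-1)^i\operatorname{tr}\bigl(g\mid \operatorname{Tor}_i^U(\mathcal O_F,\mathcal O_{U^g})\bigr)}{\det(1-g\mid N^\vee_{U^g/U})}.$$
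At $Q\in\Sigma(g)$, the Koszul complex of $f$ and the equation of $F$ shows that this term is $(1-\phi_Q(g))\tau_Q$.

Subtract the formula for $\mathcal O_F(F)$ from the formula for $\mathcal O_F$. By Lemma 3.1, adjunction and Serre duality, the left side is $1-\kappa(g)^{-1}$. On a component disjoint from $\Sigma(g)$, the bundle $\mathcal O_F(F)$ has eigenvalue 1 and is numerically trivial by Lemma 3.2, so the two contributions cancel. A point $Q\in\Sigma(g)$ contributes $(1-\phi_Q(g)^{-1})(1-\phi_Q(g))\tau_Q$. ∎

### 3.2. Restrictions on the index

Let $M(u)$ be the geometric mean of the absolute values of the conjugates of $u$. It is multiplicative. Proposition 3.4 and the inequality of arithmetic and geometric means give
$$\sum_{Q\in\Sigma(g)}M(u_Q(g))\le1.\tag{3.1}$$
For $n>1$ put $\nu(n)=M(1-\mathbf e(1/n))$. This equals $p^{1/\varphi(n)}$ if $n$ is a power of a prime $p$, where $\varphi$ is Euler's function. Otherwise it equals 1.

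**Prime divisors of $r$.** Let $g$ have prime order $p$. Write $\Sigma_p=\Sigma(g)$, $k_Q=k_Q(g)$ and $N_p=\sum_{Q\in\Sigma_p}k_Q$. In both types, $M(u_Q(g))=k_Q\nu(p)^{-2}$. If $N_p=1$, there would be a single term with $u_Q(g)=1$ and $M(u_Q(g))<1$, which is absurd. Hence
$$2\le N_p\le p^{2/(p-1)}.$$
This forces $p\le5$. For $p=2,3$ the positive numbers $u_Q(g)$ are rational, so equality holds in (3.1). Thus
$$N_2=4,\qquad N_3=3,\qquad N_5=2.\tag{3.2}$$
The group $G$ permutes $\Sigma_p$ and preserves the numbers $k_Q$. If $Q\in\Sigma_p$ and $h\in G_Q$ has order divisible by $p$, then $Q\in\Sigma(h)$, so $\Phi(h)=0$.

Suppose $Q\in\Sigma_p$ has $k=k_Q\ge2$. Then $Q$ is of type II for $g$, and $\chi_f=\chi_4^k$ on $G_Q$. The characters $\chi_1,\chi_2,\chi_3,\kappa$ are nontrivial on $\mu_p$, while $\chi_4$ is trivial on it. Put
$$D(h)=B(\chi_4(h))-B(\chi_4(h)^k).$$
The identity $\sum_{\zeta^p=1}B(\zeta s)=B(s^p)$ gives
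$$\sum_{c\in\mu_p}\Phi(hc)-\Phi(h^p)=pD(h)-D(h^p)\qquad(h\in G_Q).\tag{3.3}$$

**The cases $r=16,27,25$.** Here $p=2,3,5$ respectively. By (3.2), $\mu_{p^2}$ fixes $\Sigma_p$ pointwise.

Suppose $k=k_Q\ge2$. Since $\Phi$ vanishes on $G_Q$, (3.3) gives $D(h^p)=pD(h)$, and iterating gives $D=0$. The function $B$ is injective apart from $B(1)=B(-1)$. So $\chi_4^{k-1}=1$ or $\chi_4^2=1$. For $p=3,5$, the bound $k\le N_p$ then gives $\chi_4=1$. For $p=2$ it gives $\chi_4^2=1$, and $|G_Q|\ge8$ because the orbit of $Q$ has at most two points. In every case $\chi_4$ is trivial on $\mu_{p^2}$.

Let $h$ have order $p^2$. A character that is nontrivial on $\mu_p$ is faithful on $\mu_{p^2}$. We conclude that $M(u_Q(h))=k_Q\nu(p^2)^{-2}$ for every $Q\in\Sigma_p$. (For type II with $k_Q=1$, use $\chi_f=\chi_4$.) By (3.1), $N_p\le\nu(p^2)^2$. The right side is $2$, $3^{1/3}$, $5^{1/10}$ respectively, which contradicts (3.2).

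**The cases $r=10,18,15,12$.** Take $(p,\ell)=(2,5),(2,3),(3,5),(3,2)$ respectively. By (3.2), an element $h$ of order $p\ell$ fixes $\Sigma_p$ pointwise.

Let $Q\in\Sigma_p$. Count the characters $\chi_1,\dots,\chi_4$ with sign $+$ and $\chi_f$ with sign $-$. Let $d_m$ be the signed number of those whose value at $h$ has order $m$. Lemma 3.3 for $h$ and for $h^\ell$ gives $d_1=d_\ell=0$. Also $d_p=d(h^p)\le2$, since otherwise $h^p$ would act trivially on $W$. Therefore
$$M(u_Q(h))=k_Q(h)\,M(1-\phi_Q(h))^2\,\nu(p)^{-d_p}.$$
If $\phi_Q(h)$ has order $p$, this is at least $k_Q(h)$. Otherwise $\phi_Q(h)$ has order $p\ell$. Then $Q\in\Sigma(h^p)$, so $d_p=0$, and the same bound holds.

By (3.1), $\Sigma_p$ is a single point $Q$, and $k_Q(h)=1$. Thus $G_Q=G$ and $k=k_Q=N_p\ge3$, and $\chi_4$ must be nontrivial on $\mu_\ell$. Put $m=r/p$, a power of $\ell$, and choose $\gamma\in\mu_m$ with $\chi_4(\gamma)=\mathbf e(1/m)$. On $\mu_m$, relation (3.3) becomes
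$$\Phi(\gamma^j)-\Phi(\gamma^{pj})=pD(\gamma^j)-D(\gamma^{pj}).$$
The right side takes the following values.

| $r$ | $(p,k,m)$ | $j$ | right side |
|---|---|---|---|
| 10 | $(2,4,5)$ | $1,2$ | $-1,-1$ |
| 18 | $(2,4,9)$ | $1,2,4$ | $0,-1,-1$ |
| 15 | $(3,3,5)$ | $1,3$ | $-1,-1$ |
| 12 | $(3,3,4)$ | $1$ | $-2$ |

Summing along a row gives $\Phi(\gamma)-\Phi(\gamma^{-1})=-2$. This contradicts Lemma 3.3.

Since we may pass to subgroups, $r$ is not divisible by a prime $p\geq7$, nor by any of $10,12,15,16,18,25,27$. Hence $r\in\{1,2,3,4,5,6,8,9\}$.

### 3.3. Examples

Indices 1 to 6 occur by [Ka, P1]. It remains to construct indices 8 and 9.

In both examples below, the blow-up $W\to V$ of the origin is crepant, and its exceptional Cartier divisor $F$ has Du Val singularities. Hence $(W,F)$ is plt and $V$ is canonical. The group acts freely in codimension one and $\kappa$ is faithful. So $V/G$ is klt of index $|G|$, and $a\le1$.

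Suppose $a<1$. Then $g_0\ne1$, and the centre of $v$ on $W$ lies in $F^{g_0}$. We exclude each possible centre by one of two inequalities.

- If $F$ has an invariant local equation $\varphi$ there, then $A(v)\ge v(\varphi)\ge1$.
- At a smooth point of $W$, $A(v)$ is at least the sum of the values of three coordinates. By (2.1), this is at least the sum of the weights of $g_0$, taken in $(0,1]$.

**Index 9.** Take
$$V=(x^3+y^3+z^2s+s^4=0)\subset\mathbb C^4_{x,y,z,s},\qquad G=\tfrac19(4,7,0,3).$$
The equation has weight 3, so $\kappa$ has weight 2. The fixed locus of $\mu_3$ in $V$ is a curve. The only singularity of the cubic $F=(x^3+y^3+z^2s=0)$ is of type $D_4$. The group $\mu_3$ fixes five points of $F$.

- At $(0:0:1:0)$, the local equation $z$ of $F$ is invariant.
- At $(0:0:0:1)$, $W$ is smooth, with coordinates $x/s,y/s,z/s$ of weights $\frac19(1,4,6)$. For the eight nontrivial elements, nine times the sum of the weights is $11,13,15,17,10,21,14,16$.
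- The three points with $z=s=0$ are smooth, have stabiliser $\mu_3$, and have weights $\frac13(1,2,2)$. The sums are $5/3$ and $4/3$.

Hence $a=1$.

**Index 8.** Take
$$V=(x_1^2+x_3^2+yz=x_2^2+x_1x_3+z^3=0)\subset\mathbb C^5_{x_1,x_2,x_3,y,z},\qquad G=\tfrac18(1,3,5,0,2).$$
The equations have weights 2 and 6, so $\kappa$ has weight 3. The involution fixes only the $y$-axis in $V$. The quartic surface
$$F=(x_1^2+x_3^2+yz=x_2^2+x_1x_3=0)\subset\mathbb P^4$$
has two nodes, at the $y$-point and the $z$-point, and is otherwise smooth. The involution fixes six points of $F$.

- At the $y$-point, the local equation $y$ of $F$ is invariant.
- At the $z$-point, $W$ is smooth, with coordinates $x_i/z$ of weights $\frac18(7,1,3)$. Every sum exceeds 1.
- The four points with $y=z=0$ are smooth, have stabiliser $\mu_2$, and have weights $\frac12(1,1,1)$.

Hence $a=1$. This completes the proof of Theorem B. ∎

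## 4. Perturbing a valuation centred at a point

From now on $a$ is arbitrary, and *bounded* means bounded in terms of $a$ alone.

Given $g\in G$ and a character $\chi$, write $\chi(g)=\mathbf e(\epsilon(\chi))$ with $\epsilon(\chi)\in(-\frac12,\frac12]$. We abbreviate $\epsilon_i=\epsilon(\chi_i)$ and $\epsilon_f=\epsilon(\chi_f)$. Let $0<\eta\le1/12$. Call $g$ *small* for a list of characters if $|\epsilon(\chi)|\le\eta$ for each of them and
$$-\eta\le\epsilon(\kappa)<0 .$$
For a list of $n$ characters, a small element exists once $r>\lceil1/\eta\rceil^{n+1}$. Indeed, the pigeonhole principle gives $g\ne1$ for which all these absolute values are at most $\eta$. Since $\kappa$ is faithful, $g$ or $g^{-1}$ is small.

Our lists will have bounded length, and $\eta$ will be sufficiently small in terms of $a$. So **to bound $r$, it suffices to derive a contradiction from a small element.** A multiplicative relation with bounded exponents among the listed characters gives the same linear relation among their $\epsilon$-values.

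If $w$ is a weight for $g_0g$ with $g$ small, then $b(w)\equiv a+\epsilon(\kappa)$ modulo $\mathbb Z$. Consequently
$$b(w)\le a+\tfrac23\quad\Longrightarrow\quad b(w)<a.\tag{4.1}$$

**Lemma 4.1.** *Suppose the centre of $v$ on a model $W$ is a $G$-fixed cDV point $Q$. Suppose that, in a chart, $v(\partial f/\partial x_i)\le J$ for some $i$. Then $r$ is bounded in terms of $a$ and $J$.*

*Proof.* Say $i=4$, and write $f_4=\partial f/\partial x_4$. On $W$, the form $dx_1\wedge dx_2\wedge dx_3$ is a unit times $f_4\,\omega$. In particular $x_1,x_2,x_3$ are algebraically independent.

Choose an integer $N$ with $N/(2q)>2J+2$, and take $\eta\le1/(4qN)$. Let $g$ be small for $\chi_1,\dots,\chi_4,\chi_f$. Every monomial $\prod x_i^{n_i}$ of $f$ of degree at most $N$ then satisfies $\sum n_i\epsilon_i=\epsilon_f$.

*Construction of a new valuation.* Let $t$ be an indeterminate. Extend $v$ to $\mathbb C(W)(t^{1/r})$ by
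$$\hat v\Bigl(\sum\varphi_ct^c\Bigr)=\min_c\,(v(\varphi_c)+c),$$
and let $L$ be the completion. Put $y_i=t^{\epsilon_i}x_i$, so that $\hat v(y_i)\ge1/(2q)$. In the two differences
$$f(y)-t^{\epsilon_f}f(x),\qquad f_4(y)-t^{\epsilon_f-\epsilon_4}f_4(x),$$
all terms of degree less than $N$ cancel. So both have value at least $N/(2q)$. Since $f(x)=0$, we get
$$j:=\hat v(f_4(y))=v(f_4)+\epsilon_f-\epsilon_4\le J+1,\qquad \hat v(f(y))>2j.$$
By Hensel's lemma there is a unique $y_4'\in L$ with $f(y_1,y_2,y_3,y_4')=0$ and $\hat v(y_4'-y_4)>j$.

This solution defines a local homomorphism $\iota\colon\mathcal O_{W,Q}\to\mathcal O_L$. It is injective because $y_1,y_2,y_3$ are algebraically independent. Put $v'=\hat v\circ\iota$. It is centred at $Q$, and
$$v'(x_i)=v(x_i)+\epsilon_i\quad(i\le3),\qquad v'(f_4)=j.$$

*Integrality.* Let $\sigma$ act on $L$ by $g_0^*$ on $\mathbb C(W)$ and by $t^c\mapsto\mathbf e(c)t^c$. By (2.1), $\sigma(\psi)/\psi$ has residue $\mathbf e(\hat v(\psi))$ for every $\psi\in L^*$. We have $\sigma y_i=\chi_i(g_0g)y_i$, and uniqueness gives $\sigma y_4'=\chi_4(g_0g)y_4'$. Hence $\sigma\circ\iota=\iota\circ(g_0g)^*$. So $v'$ takes integer values on $G$-invariant functions.

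*Log discrepancy.* Put $K=\mathbb C(x_1,x_2,x_3)$, $K'=\mathbb C(y_1,y_2,y_3)$ and $s=t^{1/r}$. Let $\lambda=\bigwedge_{i\le3}dx_i/x_i$ and $\lambda'=\bigwedge_{i\le3}dy_i/y_i$. Then
$$K(s)=K'(s),\qquad \lambda\wedge ds/s=\lambda'\wedge ds/s.$$
A nontrivial restriction of a divisorial valuation to a subfield is divisorial. Thus $\hat v|_{K'}$ is divisorial, and so is $v'$. We claim that
$$A_\lambda(v')=A_{\lambda'}(\hat v|_{K'})\le A_{\lambda'\wedge ds/s}(\hat v|_{K'(s)})=A_\lambda(v).$$
To see the inequality, write $\hat v|_{K'}=c\operatorname{ord}_D$ for a smooth divisor $D$ on a smooth model $Y$ of $K'$. The difference of the two sides is the log discrepancy of $\hat v$ for the log canonical pair $(Y\times\mathbb P^1,\ D\times\mathbb P^1+Y\times\{0,\infty\})$, so it is nonnegative. The corresponding difference for $K$ is zero, because $\hat v$ is monomial for the corresponding pair. This proves the claim.

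Finally,
$$A(v')=A_\lambda(v')+\sum_{i\le3}v'(x_i)-v'(f_4)\le A(v)+\sum_{i=1}^4\epsilon_i-\epsilon_f=a+\epsilon(\kappa)<a.$$
Since $v'$ is admissible, this is a contradiction. ∎

**Proposition 4.2.** *If the centre of $v$ on a model $W$ is a $G$-fixed cDV point $Q$, then $r$ is bounded.*

*Proof.* If $Q$ is smooth, Lemma 4.1 applies with $J=0$. So assume that $Q$ is singular.

*Step 1: sections with bounded Milnor number.* Suppose some hypersurface section $S\ni Q$ is Du Val with Milnor number $n$. The Jacobian ideal $\mathfrak j$ of $W$ restricts to an ideal containing $\mathfrak m_{S,Q}^n$. The pair $(S,\mathfrak m_{S,Q}^{1/6})$ is log canonical, since the fundamental cycle has coefficients at most 6. By inversion of adjunction, $(W,\mathfrak j^{1/(6n)})$ is log canonical. So $v(\mathfrak j)\le6na$. If $n$ is bounded, Lemma 4.1 finishes the proof.

*Step 2: normal forms.* We may now assume that the general section is of type $A_n$ with $n\ge2$, or $D_n$ with $n\ge5$. In the first case the quadratic part of $f$ has rank two. In the second case it is $x^2$, and the cubic part modulo $x$ is $y^2z$, for independent semi-invariant linear forms $x,y,z$.

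Split off the quadratic part. In the second case, also remove the higher terms divisible by $y^2$ or $yz$, degree by degree. These coordinate changes are equivariant. They bring $f$ to one of the forms
$$f=xy+p(z,s),\qquad f=x^2+z^\delta y^2+y\,k(s)+p(z,s).$$
In type $A$ we have $\delta=0$, $k=0$ and $\operatorname{ord}p\ge3$. In type $D$ we have $\delta=1$, $\operatorname{ord}k\ge3$ and $\operatorname{ord}p\ge4$. The coordinate changes are formal, but only finitely many terms matter below, so they can be truncated at a high order.

Put $m=\min(\operatorname{ord}p,\ 2\operatorname{ord}k-1)$. It is finite because $W$ is normal. For general $c$, the section $s=cz$ has type $A_{m-1}$ or $D_{m+1}$. By Step 1, we may assume that $m$ is as large as we wish in terms of $a$.

*Step 3: a lower bound for $a$.* The pair
$$\bigl(\mathbb C^4,\ (f=0)+(1-\tfrac\delta2)(z=0)+(s=0)\bigr)$$
is log canonical. To check this, degenerate $f$ to its initial form for the weights $(1,1,1,1)$ if $\delta=0$, and $(3,2,2,2)$ if $\delta=1$. For $\delta=0$ we get normal crossings. For $\delta=1$, the double cover $z=\zeta^2$ gives the divisor $(x+i\zeta y)(x-i\zeta y)s=0$, which is log canonical by inversion of adjunction. Restricting to $W$, we obtain
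$$a\ge(1-\tfrac\delta2)v(z)+v(s).\tag{4.2}$$

*Step 4: a better weight.* Let $g$ be small for $\chi_z,\chi_s$. We construct a weight $w$ for $g_0g$, starting with
$$w(z)=v(z)+\epsilon(\chi_z),\qquad w(s)=v(s)+\epsilon(\chi_s).$$
Both lie in $[1/(2q),\,2a+1]$. Put $T=\min(w(p),\ 2w(k)-w(z))$. Since $m$ is large, $T>2+w(z)$.

If $f=xy+p$, choose $w(x)\in(0,1]$ in the required class modulo $\mathbb Z$, and put $w(y)=T-w(x)$. The initial form is $xy+p_0$ with $p_0\ne0$, and $b(w)=w(z)+w(s)$.

In the other case put $T_x=2w(x)$ and $T_y=2w(y)+\delta w(z)$. Each is prescribed modulo 2 and is congruent to $T$ modulo 1. If $k\ne0$, then $\chi_k=\chi_y\chi_z$, so $T_y\equiv2w(k)-w(z)$ modulo 2. Choose $T_x,T_y\in\{T,T+1\}$. If both equal $T+1$, replace both by $T-1$. Then all weights are positive and $w(f)=\min(T_x,T_y)$. There are three possibilities for the initial form.

- If $T_x=T_y$, it is $x^2$ plus a nonzero polynomial in $y,z,s$.
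- If $T_x<T_y$, the congruence for $T_y$ forces $w(p)=T$. The initial form is $x^2+p_0$ with $p_0\ne0$.
- If $T_x>T_y$, it is $z^\delta y^2+yk_0(s)+p_0(z,s)$ with $(k_0,p_0)\ne(0,0)$. Its discriminant $k_0^2-4z^\delta p_0$ is nonzero.

For both normal forms, the initial form therefore has a simple factor other than a coordinate. By (4.2),
$$b(w)\le(1-\tfrac\delta2)w(z)+w(s)+\tfrac12\le a+\tfrac12+2\eta.$$
Now (4.1) contradicts Lemma 2.1(2). ∎

## 5. The orbit of a minimising divisor

This section treats the case $a<1$. We need two lemmas on surfaces.

**Lemma 5.1.** *Let $(S,\Delta)$ be a log canonical surface germ over an algebraically closed field of characteristic zero, with $S$ klt. Let a group act on the pair, not necessarily linearly over the ground field. Suppose it transitively permutes $n$ exceptional divisors of log discrepancy at most $1-c$, where $c>0$. Then $n\le2/c$.*

*Proof.* Since $S$ has a rational singularity, there is a normal model extracting exactly these divisors. It is equivariant and $\mathbb Q$-factorial, and its crepant boundary is effective. The bipartite graph of exceptional curves and their intersection points is a finite tree, so the group fixes a vertex. Hence either $n=1$, or all $n$ curves pass through one point. At a point of a $\mathbb Q$-factorial log canonical surface pair, the boundary coefficients sum to at most 2 [K+, Theorem 18.22]. ∎

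Put $\mathcal H_q=\{1-\frac{j}{qm}: j,m\in\mathbb Z,\ 0\le j\le q,\ m\ge1\}$.

**Lemma 5.2.** *Let $(S,\Delta)$ be a projective dlt surface pair with coefficients in $\mathcal H_q$ and with $-(K_S+\Delta)$ ample. Let a finite cyclic group $H$ act on the pair, and let $\Gamma$ be a component of $\Delta$.*

1. *The size of the orbit of $\Gamma$ is bounded in terms of $q$.*
2. *If $\Gamma$ is invariant, it has a nonconstant semi-invariant rational function whose degree is bounded in terms of $q$.*

*Proof.* The quotient $S/H$ is of Fano type. The quotient pair is log canonical, has coefficients in $\mathcal H_q$, and has ample anti-log-canonical divisor. Such a pair has an $n$-complement dominating its boundary, with $n$ depending only on $q$ [B, Theorem 1.7]. Pulling it back gives an invariant $\Delta^+\ge\Delta$ such that $(S,\Delta^+)$ is log canonical and $n(K_S+\Delta^+)\sim0$.

The surface $S$ is rational. Take its minimal resolution and run an $H$-MMP. We reach a smooth surface $S'$ that is a del Pezzo surface or an equivariant conic bundle over $\mathbb P^1$. It carries an effective crepant boundary $\Delta'$ with $n(K_{S'}+\Delta')\sim0$.

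The log discrepancy of $\Gamma$ for $(S',\Delta')$ is at most $1-1/n$. So the centre of $\Gamma$ is a component or a singular point of $\operatorname{Supp}\Delta'$. By Lemma 5.1, for (1) it suffices to bound the orbit of this centre. Statement (2) is clear when $\Gamma$ is rational, and in particular when the centre is a point.

Suppose $S'$ is a del Pezzo surface. In the embedding by $-3K_{S'}$, the curve $\operatorname{Supp}\Delta'$ has degree at most $27n$. This bounds the number of its components and singular points. A suitable ratio of two eigensections of $-3K_{S'}$ gives (2).

Suppose $S'$ is a conic bundle. The horizontal part of $\operatorname{Supp}\Delta'$ has degree at most $2n$ over $\mathbb P^1$. This proves both statements if the centre is horizontal. Otherwise $\Gamma$ is rational, and its centre lies in a fibre with log canonical threshold at most $1-1/n$. Nefness of the moduli part in the canonical bundle formula [PS, §§7–8] gives
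$$\sum_{t\in\mathbb P^1}\bigl(1-\operatorname{lct}(S',\Delta';S'_t)\bigr)\le2.$$
So there are at most $2n$ such fibres. Each contains at most two components and at most $2n+1$ singular points of $\operatorname{Supp}\Delta'$. ∎

**Proposition 5.3.** *Assume $a<1$.*

1. *The $G$-orbit of $E$ has bounded size.*
2. *Suppose $E$ is invariant and birational to $Z\times\mathbb P^1$, where $Z$ is a smooth projective curve of positive genus. Then $Z$ has a nonconstant semi-invariant rational function of bounded degree.*

*Proof.* Put $X_0=V/\langle g_0\rangle$ and $c=1-a$. The translates of $E$ all have inertia group $\langle g_0\rangle$. They therefore correspond bijectively to divisors $E=E_1,\dots,E_n$ over $X_0$, with the same function fields and with log discrepancy $a$.

(1) Extract exactly these divisors by the equivariant MMP, and pass to the ample model $Y\to X_0$ of $-\sum E_j$. By negativity some $E_j$ survives on $Y$, and then all survive by symmetry. The pair $(Y,c\sum E_j)$ is klt, and the fibre over the closed point is $\bigcup E_j$.

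This fibre contains a $G$-fixed point $Q$. Indeed, (T3) gives an invariant rational surface over the closed point of $X_0$. Choose a smooth equivariant projective model of it that maps to $Y$. The cyclic group $G$ has a fixed point on that model by the holomorphic Lefschetz formula, and we let $Q$ be its image. By transitivity, all $E_j$ pass through $Q$.

Take an equivariant plt blow-up of $(Y,c\sum E_j)$ at $Q$, with exceptional surface $S$. By (T2), the different on $S$ has coefficients in $\mathcal H_q$. The strict transform of $E_1$ meets the $\mathbb Q$-Cartier divisor $S$ in a curve. Let $\Gamma$ be a component of this curve. By (T2), $\Gamma$ is a component of the different and lies on fewer than $1/c$ of the strict transforms of the $E_j$. Each of these strict transforms contains a translate of $\Gamma$. So Lemma 5.2(1) bounds $n$.

(2) Take an equivariant log resolution $Y_0\to X_0$ on which $E$ appears, with reduced exceptional divisor $\Theta_0$. Run the equivariant $(K_{Y_0}+\Theta_0)$-MMP over $X_0$. Each pair $(Y_i,\Theta_i)$ is dlt. The divisor $K_{Y_i}+\Theta_i$ exceeds the pull-back of $K_{X_0}$ by an effective divisor with support $\Theta_i$. Thus $E$ has log discrepancy at most $a$ for every $(Y_i,\Theta_i)$, and the last model is small over $X_0$.

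We claim that on some $Y_i$ the centre of $E$ is a curve $C$ with a nonconstant semi-invariant function of bounded degree. This is clear if the centre is ever a rational curve, so suppose that it never is.

The one-dimensional fibres of the MMP contractions, and of the final small morphism, consist of rational curves, because the first higher direct image of the structure sheaf vanishes. So the final centre of $E$ is a point. Consider the first step after which the centre is a point. Before this step, the centre is $E$ itself or an irrational curve. The step must therefore contract to a point a component $S$ of $\Theta_i$ that contains the centre.

Put $\Delta=\operatorname{Diff}_S(\Theta_i-S)$. The pair $(S,\Delta)$ is dlt with standard coefficients, and $-(K_S+\Delta)$ is ample. In particular $S$ is rational. So $S\ne E$, and the centre is an irrational curve $C\subset S$.

The coefficient of $C$ in $\Delta$ is not 1, since adjunction would then make $C$ rational. Hence $S$ is the only component of $\Theta_i$ containing $C$, and $S$ is invariant. The coefficient is not 0 either. Otherwise $Y_i$ and $\Theta_i$ would be smooth at the generic point of $C$, and $E$ would have log discrepancy at least 1. Lemma 5.2(2) now proves the claim.

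Let $K$ be the algebraic closure of $\mathbb C(C)$ in $\mathbb C(E)$. Complete $(Y_i,\Theta_i)$ at the generic point of $C$ and extend the residue field to its algebraic closure. Over the resulting surface germ, $E$ splits into $[K:\mathbb C(C)]$ Galois-conjugate rational curves. Their rationality implies $K=\mathbb C(Z)$. Lemma 5.1 gives $[K:\mathbb C(C)]\le2/c$. Pulling back the function from $C$ proves (2). ∎

## 6. Proof of Theorem A

If $a>1$, then $o\in V$ is cDV by (T1), and Proposition 4.2 applies with $W=V$. If $a=1$, we use Theorem B.

Assume $a<1$. By Proposition 5.3(1), we may replace $G$ by the stabiliser of $E$. By (4.1) and Lemma 2.1(1):

> $(*)$ If $g$ is small, there is no weight $w$ for $g_0g$ with $b(w)\le a+\frac23$.

### 6.1. Reduction to two cases

Take a terminal model $W$. The centre $Z$ of $v$ on $W$ is $G$-invariant and is fixed pointwise by $g_0$. If $Z$ is a point, Proposition 4.2 applies.

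**Suppose $Z$ is a curve.** Choose $g_0$-semi-invariant normal coordinates $x,y$ at a general point of $Z$. Then $1>a\ge v(x)+v(y)$. Equality holds because the two sides are congruent modulo $\mathbb Z$ by (2.1). So $v$ is monomial, and $E$ is birational to $Z\times\mathbb P^1$.

In a chart at any $Q\in Z$, let $\alpha_i\in[0,1)\cap\frac1q\mathbb Z$ be the weights of $g_0$. Comparison with a nearby smooth point shows that they are $0$, $v(x)$, $v(y)$ and the weight of $\chi_f(g_0)$. According to whether the last of these is nonzero or zero, one of the following holds after reordering.

- **(α)** Only $\alpha_1$ is zero, $Z$ is the $x_1$-axis, and $\sum\alpha_i-\alpha(f)\le a$.
- **(β)** Only $\alpha_1,\alpha_2$ are zero, $\alpha_3+\alpha_4=a$, and $f$ is $g_0$-invariant. The series $f(x_1,x_2,0,0)$ is nonzero, and $Z$ lies in the plane curve that it defines.

At smooth points we give the extra coordinate the character $\kappa$, so that (α) holds there.

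**Suppose $Z=E$ is a divisor.** Then $a=1/q$. Run the equivariant $(K_W+\varepsilon E)$-MMP over $V$, with $0<\varepsilon\ll1$. After some flops, it contracts $E$. Replace $W$ by the terminal model reached just before this contraction $W\to W'$. Since $g_0\ne1$ fixes $E$ pointwise, $E$ is smooth wherever $W$ is smooth.

Suppose $E$ is contracted onto a curve $Z'$. The only crepant divisor over $W'$ is $E$, so every point of $W'$ is cDV by (T1). Over a general point of $Z'$ the exceptional fibre is smooth and connected. Hence the transversal singularity is $A_1$, and $E$ is birational to $Z'\times\mathbb P^1$.

The element $g_0$ acts by $\mathbf e(1/q)$ on the conormal bundle of the $(-2)$-curve. It therefore acts by the same scalar on the cotangent space of the $A_1$ point. So its weights are $\alpha=(0,\frac1q,\frac1q,\frac1q)$ at a general point of $Z'$, and hence in a chart at every point of $Z'$. Thus $Z'$ is the $x_1$-axis. Since $W'$ is singular along it, $\alpha(f)\ge2/q$. So (α) holds for $Z'\subset W'$.

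Two cases remain: a curve centre satisfying (α) or (β), and a divisor $E$ that is contracted to a point.

### 6.2. A curve centre

We write $Z\subset W$ for the centre in either of the curve situations above.

First suppose that (α) holds at a $G$-fixed point, and that $g$ is small for the coordinates there, with $\epsilon_1\ge0$. Then $w_i=\alpha_i+\epsilon_i$ is a weight for $g_0g$, and $w_i\ge(1-q\eta)\alpha_i$ for all $i$. Hence
$$b(w)\le\sum\alpha_i+4\eta-(1-q\eta)\Bigl(\sum\alpha_i-a\Bigr)\le a+(4+3q)\eta.\tag{6.1}$$
This contradicts $(*)$.

Let $H\ni g_0$ be the kernel of the action of $G$ on $Z$. Apply the preceding paragraph to the group $H$ at a general point of $Z$, where $\epsilon_1=0$. It shows that $|H|$ is bounded. We may therefore take $\eta<1/|H|$, and then no small element lies in $H$.

The normalisation $\bar Z$ has a nonconstant semi-invariant rational function $\psi$ of bounded degree. This is clear if $\bar Z$ is rational, and follows from Proposition 5.3(2) otherwise. After passing to a subgroup of bounded index containing $H$, we may assume that $G$ fixes a zero and a pole of $\psi$. Let their orders be $n_0,n_\infty$, and let their cotangent characters be $\rho_0,\rho_\infty$. Then $\rho_0^{n_0}\rho_\infty^{n_\infty}=1$.

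Choose $g$ small for $\rho_0,\rho_\infty$ and for the coordinates of charts at the images of both points. Then
$$n_0\,\epsilon(\rho_0)+n_\infty\,\epsilon(\rho_\infty)=0.$$
Neither term is zero, because $g\notin H$. So at one of the two points the cotangent character $\rho$ has $\theta:=\epsilon(\rho)>0$. Let $Q\in Z$ be the image of that point. If (α) holds at $Q$, then $\epsilon_1=\theta$, and (6.1) gives a contradiction.

Suppose (β) holds at $Q$, and put $m=\operatorname{ord}f(x_1,x_2,0,0)$. Every monomial of $f$ involving $x_3$ or $x_4$ has positive integral $\alpha$-weight. So $f$ has order at least 1 for the weights $(\frac1m,\frac1m,\alpha_3,\alpha_4)$. Since $(\mathbb C^4,(f=0))$ is log canonical, $2/m+a\ge1$. Thus $m$ is bounded.

Let $m_1\le m_2\le\infty$ be the orders of $x_1,x_2$ on the chosen branch of $Z$, after exchanging the two coordinates if necessary. Then $m_1\le m$, so $\epsilon_1=m_1\theta>0$. If $\epsilon_2>0$, the weight $w_i=\alpha_i+\epsilon_i$ has $b(w)\le\sum w_i\le a+4\eta$. This contradicts $(*)$.

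Suppose $\epsilon_2\le0$. Then $m_2\theta\ge1-\eta$, because $m_2\theta$ is either infinite, or positive and congruent to $\epsilon_2$ modulo $\mathbb Z$. Take
$$w=(\epsilon_1,\ 1+\epsilon_2,\ \alpha_3+\epsilon_3,\ \alpha_4+\epsilon_4).$$
The monomials of $f$ are of three kinds.

- Those involving $x_3$ or $x_4$ have weight at least $1-q\eta$.
- Those involving $x_2$ have weight at least $1-\eta$.
- If $x_1^k$ is the lowest pure power of $x_1$ in $f$, then $km_1\ge m_2$, because $f$ vanishes on the branch. Its weight is $km_1\theta\ge1-\eta$.

Thus $w(f)\ge1-q\eta$ and $b(w)\le a+(4+q)\eta$. This again contradicts $(*)$.

### 6.3. A divisor contracted to a point

Now $E$ is a Cartier divisor with isolated singularities on the terminal model $W$, and $-K_E=-E|_E$ is ample. So $E$ is a normal Gorenstein del Pezzo surface.

By [HW], $-3K_E$ is very ample. Moreover, either $E$ has Du Val singularities and $K_E^2\le9$, or $E$ is a cone over an elliptic curve whose vertex is simple elliptic of degree $K_E^2$. Such a vertex has embedding dimension $\max(3,K_E^2)$, which here is at most 4. In both cases, an eigenbasis $s_0,\dots,s_n$ of $H^0(-3K_E)$ embeds $E$ in $\mathbb P^n$ with $n\le54$ and degree at most 81. In particular, $E$ is cut out set-theoretically by semi-invariant forms of degree 81.

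Choose $g$ small for the characters of the $s_i$, with $162\eta<1$. These forms are then homogeneous for the weights $\epsilon(\chi_{s_i})$. So the one-parameter group with integral weights $r\epsilon(\chi_{s_i})$ preserves $E$.

Suppose $s_0$ has the least weight. The coordinate ring $R$ of $E\cap(s_0\ne0)$ is graded by nonnegative rational numbers and is generated in degrees in $[0,2\eta]$. The element $g$ acts on $R_d$ by $\mathbf e(d)$. Let $Q$ be a general point of the closed subvariety $\operatorname{Spec}(R/R_{>0})$. It is fixed by $g$ and $g_0$. The cotangent space of $E$ at $Q$ has degrees in $[0,2\eta]$.

**Suppose $W$ is smooth at $Q$.** Choose semi-invariant coordinates with $E=(x_3=0)$. Then $\epsilon_1,\epsilon_2\in[0,2\eta]$ and $\epsilon_3=\epsilon(\kappa)-\epsilon_1-\epsilon_2$. The monomial valuation with weights $(\epsilon_1,\epsilon_2,\frac1q+\epsilon_3)$ is admissible. Its log discrepancy is $a+\epsilon(\kappa)<a$, a contradiction.

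**Suppose $W$ is singular at $Q$.** Since $W$ has isolated singularities and $Q$ is general, $R_0=\mathbb C$. So all degrees of the cotangent space of $E$ at $Q$ are positive.

In a chart, the eigenvalues of $g_0$ are $1,1,\mathbf e(1/q)$ and $\chi_f(g_0)$. If $\chi_f(g_0)\ne1$, the Cartier divisor $E$ would be a plane and $W$ would be smooth. So we may take the weights of $g_0$ to be $(0,0,0,1/q)$. The fixed scheme $W\cap(x_4=0)$ is a hypersurface in $\mathbb C^3$ that is smooth outside $Q$. It is therefore normal, and equals $E$ near $Q$.

Thus $x_1,x_2,x_3$ form a basis of the cotangent space of $E$, and $\epsilon_1,\epsilon_2,\epsilon_3\in(0,2\eta]$. A Du Val or simple elliptic hypersurface singularity has multiplicity at most 3. So $\epsilon_f\in(0,6\eta]$, and (2.2) gives $|\epsilon_4|\le7\eta$. The vector
$$w=(\epsilon_1,\ \epsilon_2,\ \epsilon_3,\ \tfrac1q+\epsilon_4)$$
is a weight for $g_0g$ with $b(w)\le\sum w_i\le a+13\eta$. This contradicts $(*)$.

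In every case $r$ is bounded. This proves Theorem A. ∎
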